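\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\bx}{{\bf x}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title[Convergence of Nash equilibria without monotonicity]{Local regularity of the master equation and sharp convergence of Nash equilibria for mean field games without monotonicity}
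\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large population limit of closed-loop Nash equilibria when the couplings are smooth but neither monotone nor potential, so that the master equation need not have a global classical solution. Suppose that the weak mean field equilibrium from a given initial condition is unique, and remains so under small smooth perturbations of the data. We prove that the master equation then has a classical solution near the whole trajectory, that the values of the $N$-player game converge at the rate $1/N$, and that the empirical measure of every $\ep$-Nash equilibrium has mean square error $O(1/N+\ep)$. If public randomization is allowed, this uniqueness is also necessary for the last bound to hold near the initial condition.
\end{abstract}
\maketitle

\section*{Introduction}

We ask how fast closed-loop Nash equilibria of games with many players approach their mean field limit when the couplings have no monotone or variational structure. In this generality the master equation develops singularities, and the usual route to a rate is closed. We find an open set of initial conditions on which the equation is classically solvable and the convergence is as fast as in the monotone case. This set is the largest open set on which the optimal error bound for approximate equilibria holds. It consists exactly of the points where the limit is unique in a way that survives small perturbations.

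\subsection*{The background}
Consider $N$ players on the torus $\T^d$. Player $i$ controls
\be\label{state}
X^i_t=x^i+\int_{t_0}^t\alpha^i_r\,dr+\sqrt2\,(B^i_t-B^i_{t_0}),
\ee
where the $B^i$ are independent Brownian motions, observes all the positions, and minimizes
$$
\E\Big[\int_{t_0}^T\big(L(X^i_t,\alpha^i_t)+F(X^i_t,m^N_t)\big)dt+G(X^i_T,m^N_T)\Big].
$$
Here $m^N_\bx=\frac1N\sum_j\delta_{x^j}$ and $m^N_t=m^N_{{\bf X}_t}$. With $H(x,p)=\sup_a\{-a\cdot p-L(x,a)\}$, the values of a Markovian equilibrium solve the Nash system
\be\label{Nash}
\begin{cases}
\displaystyle-\partial_tv^{N,i}-\sum_j\Delta_{x^j}v^{N,i}+H(x^i,D_{x^i}v^{N,i})
+\sum_{j\ne i}H_p(x^j,D_{x^j}v^{N,j})\cdot D_{x^j}v^{N,i}=F(x^i,m^N_\bx),\\
v^{N,i}(T,\bx)=G(x^i,m^N_\bx).
\end{cases}
\ee
The expected limit is described by the mean field game system of Lasry and Lions \cite{LL},
\be\label{MFG}
\begin{cases}
-\partial_tu-\Delta u+H(x,Du)=F(x,m(t)),&u(T)=G(\cdot,m(T)),\\
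\partial_tm-\Delta m-\dv(mH_p(x,Du))=0,&m(t_0)=m_0.
\end{cases}
\ee
Its solutions are the characteristics of the master equation
\be\label{ME}
-\partial_tU-\Delta_xU+H(x,D_xU)-\partial_mU\big[\Delta m+\dv\big(mH_p(\cdot,D_xU(t,\cdot,m))\big)\big]=F(x,m),
\ee
with $U(T,\cdot,\cdot)=G$, where $\partial_mU[\mu]$ is the derivative of $U(t,x,\cdot)$ at $m$ in the direction $\mu$.

There are two general approaches to this limit. Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} solved \eqref{ME} for monotone couplings and showed that a global classical solution approximates $v^{N,i}$ to order $1/N$. Finer results under the same smoothness are due to Delarue, Lacker and Ramanan \cite{DLR} and Arnese and Lacker \cite{AL}. Rates are also known under other global hypotheses: displacement monotonicity in Jackson and M\'esz\'aros \cite{JM}, semimonotonicity in Cirant, Jackson and Redaelli \cite{CJR}, and dissipativity in Possama\"i and Tangpi \cite{PT}.

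The second approach is by compactness. Lacker \cite{La} proved, without structural hypotheses, that every limit of closed-loop approximate equilibria is a \emph{weak} equilibrium, in which $m$ is random and is revealed as time passes; see also Djete \cite{Dj} and Lacker and Le Flem \cite{LLF}. This gives convergence whenever the weak equilibrium is unique, but gives no rate. More is known in particular models with several equilibria, such as the two-state game of Cecchin, Dai Pra, Fischer and Pelino \cite{CDFP} and the linear-quadratic games of \cite{DF,CeDi}. The lack of a general theory between the two approaches is pointed out by Daudin, Delarue and Jackson \cite{DDJ}.

The cooperative problem is better understood. Building on Briani and Cardaliaguet \cite{BC}, Cardaliaguet and Souganidis \cite{CS} showed that the value function of a nonconvex mean field control problem is smooth wherever the minimizer is unique and stable. They proved, by concatenating minimizers and using the backward uniqueness method of Lions and Malgrange \cite{LM}, that both properties hold along optimal trajectories. They then compared the particle system with the limit inside a tube around such a trajectory. Cardaliaguet, Jackson, Mimikos-Stamatopoulos and Souganidis \cite{CJMS} improved the resulting rate to $1/N$.

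\subsection*{The results}
We carry the idea of \cite{CS} over to Nash equilibria. Let $\cO$ be the set of initial conditions whose equilibrium is stable at all times and runs through the interior of the set where weak equilibria are unique. Theorem \ref{thm.reg} says that \eqref{ME} has a classical solution in $\cO$, and that membership in $\cO$ is equivalent to robust uniqueness at the initial point alone. Theorem \ref{thm.rate} gives the rates in $\cO$, for all path-dependent approximate equilibria. Theorem \ref{thm.nec} is its converse. The statements are in section \ref{sec.1}.

Two ingredients of \cite{CS,CJMS} are unavailable for games. The first is minimality: an equilibrium can be unstable, and two equilibria cannot be concatenated. We concatenate them \emph{at random} instead. If a second equilibrium starts from a point near the trajectory, the population can switch to it with small probability. A small change of the running cost makes this an exact weak equilibrium. If stability fails at some time, the Lions--Malgrange argument provides such a second equilibrium after a small change of the terminal cost. Randomizations of this kind are familiar in the economic theory of sunspots; see Azariadis and Guesnerie \cite{AG}.

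The second missing ingredient is a global rate, which in \cite{CS,CJMS} controls the error on the boundary of the tube. We show that none is needed. As in \cite{CJMS}, the boundary error enters multiplied by the exit probability. The energy estimate of \cite{CDLL}, stopped at the exit time, bounds the exit probability by $C(N^{-2}+\ep)$ plus this same product. A version of the compactness argument of \cite{La} makes the boundary error small, so the product can be absorbed.

Unlike its counterpart in \cite{CS}, the set $\cO$ is not dense in general, because multiplicity of equilibria can persist on open sets. We do not address selection there. We also do not treat common noise, and, as in \cite{CDLL}, the Hamiltonian is globally Lipschitz in $p$.

\medskip\noindent{\bf Organization of the paper.}
Section \ref{sec.1} contains the setting, the theorems, some standard tools and an example. In section \ref{sec.2} we construct $U$ and show that robust uniqueness implies membership in $\cO$. Section \ref{sec.3} gives the rates, and section \ref{sec.4} the two converse implications. The backward uniqueness lemma is proved in the appendix.

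\subsection*{Notations}
We write $\|\cdot\|_k$ for the norm of $H^k=H^k(\T^d)$, $\la\cdot,\cdot\ra$ for the duality pairing, and $S_t=e^{t\Delta}$. We fix an integer $s>d/2+3$. The set $\cP$ of probability measures on $\T^d$ is compact in $H^{2-s}$, and $\|\cdot\|_{-s}$ metrizes its weak topology. Multiplication is bounded from $H^s\times H^{\pm s}$ to $H^{\pm s}$. Paths defined on $[t,T]$ are taken to be constant on $[0,t]$. Filtrations satisfy the usual conditions. The constants $c,C>0$ may vary between occurrences and never depend on $N$ or $\ep$.

\section{The setting, the main theorems and some standard tools}\label{sec.1}

\subsection*{The assumptions}
We assume that
\be\label{assH}
H\in C^\infty(\T^d\times\R^d),\qquad |H_p|\le R,\qquad 0<H_{pp}\le CI_d,
\ee
and that $F$ and $G$ are defined for distributions $m$ and satisfy, for every $k\geq 0$,
\be\label{assF}
\begin{cases}
\text{$m\mapsto F(\cdot,m)$ and $m\mapsto G(\cdot,m)$ are $C^\infty$ from $H^{-k}$ to $H^k$,}\\
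\text{with derivatives of all orders bounded on bounded sets.}
\end{cases}
\ee
Smooth functions of $x$ and of finitely many convolutions of $m$ with smooth kernels are examples. We refer to the two conditions together as
\be\label{ass}
\text{\eqref{assH} and \eqref{assF}.}
\ee
We set $L(x,a)=\sup_p\{-a\cdot p-H(x,p)\}$, which is bounded below and is infinite for $|a|>R$, and
$$\Lambda(x,a,p)=L(x,a)+H(x,p)+a\cdot p.$$
Then
\be\label{Lam}
\Lambda(x,a,p)\ge c|a+H_p(x,p)|^2\quad\text{and}\quad \Lambda(x,-H_p(x,q),p)\le C|p-q|^2 .
\ee
For the first inequality, test the supremum at $p-c'(a+H_p(x,p))$ with $c'$ small. The second is Taylor's formula.

A \emph{perturbation} is a pair $\pi=(f,\kappa)$ with $f\in C([0,T];C^\infty(\T^d))$ and $\kappa\in C^\infty(\T^d\times\T^d)$. \emph{The game $\pi$} has the couplings $F(x,m)+f(t,x)$ and $G(x,m)+\int\kappa(x,y)m(dy)$. We put $|f|_k=\sup_t\|f(t)\|_k$ and $|\pi|_k=|f|_k+\|\kappa\|_{C^k}$. When no perturbation is mentioned, $\pi=0$.

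\subsection*{The equilibria}
An \emph{equilibrium} from $(t_0,m_0)$ is a solution of \eqref{MFG} with $u$ classical and $m\in C([t_0,T];\cP)$ distributional. By Schauder's theorem there is always at least one, in every game $\pi$; see \cite{LL,CDLL}. Following \cite{BC}, we call it \emph{stable at time $t_1\in[t_0,T]$} if zero is the only solution in $C([t_1,T];H^{s+1}\times H^{-s})$ of
\be\label{LS}
\begin{cases}
-\partial_tz-\Delta z+H_p(x,Du)\cdot Dz=\partial_mF(x,m(t))[\mu(t)],\\
\partial_t\mu-\Delta\mu-\dv(\mu H_p(x,Du))-\dv(mH_{pp}(x,Du)Dz)=0,\\
\mu(t_1)=0,\qquad z(T)=\partial_mG(\cdot,m(T))[\mu(T)].
\end{cases}
\ee
The next definition is the analytic form of the weak equilibria of \cite{CDL,La}.

\begin{defn}
A \emph{weak equilibrium} from $(t_0,m_0)$ is an adapted pair $(u,m)$ on a filtered probability space with the following properties. The process $m$ is continuous in $\cP$, and $u$ is bounded and c\`adl\`ag in $C^2(\T^d)$. The second line of \eqref{MFG} and $u(T)=G(\cdot,m(T))$ hold almost surely. For each $x$,
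$$u(t,x)+\int_{t_0}^t\big(\Delta u(r,x)-H(x,Du(r,x))+F(x,m(r))\big)dr\quad\text{is a martingale.}$$
\end{defn}

Let $\cW\subset[0,T]\times\cP$ be the set of points from which the weak equilibrium is unique in law. At such a point it is the equilibrium $(u,m)$, and we set $U(t_0,x,m_0)=u(t_0,x)$. We define
\be\label{defO}
\cO=\left\{(t_0,m_0)\in\cW:\begin{array}{l}\text{for every $t\in[t_0,T]$, the equilibrium $(u,m)$ is stable}\\ \text{at time $t$ and $(t,m(t))\in\operatorname{int}\cW$}\end{array}\right\},
\ee
the interior being relative to $[0,T]\times\cP$.

\begin{defn}
Uniqueness is \emph{robust} at $(t_0,m_0)$ if there are $k$ and $c>0$ such that the game $\pi$ has only one weak equilibrium from $(t_1,m_1)$ whenever $|t_1-t_0|+\|m_1-m_0\|_{-s}+|\pi|_k<c$.
\end{defn}

We use the weak formulation of the $N$-player game. A \emph{control} is a progressively measurable process bounded by $R$. A \emph{profile} from $(t_0,\bx)$ consists of a filtered probability space, a Brownian motion $(B^1,\dots,B^N)$ of this filtration, controls $\alpha^i$, and the states \eqref{state}. When player $i$ deviates to a control $\beta$, the probability is multiplied by $\zeta_T$, where $\zeta$ is the stochastic exponential of $2^{-1/2}\int_{t_0}^\cdot(\beta-\alpha^i)\cdot dB^i$. Her cost is then
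$$
J^i(\beta)=\E\Big[\zeta_T\Big(\int_{t_0}^T\big(L(X^i_t,\beta_t)+F(X^i_t,m^N_t)\big)dt+G(X^i_T,m^N_T)\Big)\Big].
$$
The profile is an \emph{$\ep$-Nash equilibrium} if
$$\frac1N\sum_i\Big(J^i(\alpha^i)-\inf_\beta J^i(\beta)\Big)\le\ep.$$
If the filtration is generated by the states, this covers the closed-loop path-dependent equilibria of \cite{La}. A larger filtration allows for public randomization.

\subsection*{The results}
The first theorem describes $\cO$.

\begin{thm}\label{thm.reg}
Assume \eqref{ass}. The set $\cO$ is open, and equilibria which start in $\cO$ stay in $\cO$. In this set $U$ is a classical solution of \eqref{ME} and is $C^\infty$ in $m$. Moreover, $(t_0,m_0)\in\cO$ if and only if uniqueness is robust at $(t_0,m_0)$.
\end{thm}

The second gives the rates.

\begin{thm}\label{thm.rate}
Assume \eqref{ass} and let $K\subset\cO$ be compact. There is $C>0$ with the following property. Let $(u,m)$ be the equilibrium from $(t_1,m_1)\in K$. For all $N\geq1$, $\ep\ge0$ and $\bx\in(\T^d)^N$, every $\ep$-Nash equilibrium from $(t_1,\bx)$ satisfies
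\be\label{rate}
\E\Big[\sup_{t\in[t_1,T]}\|m^N_t-m(t)\|_{-s}^2\Big]\le C\Big(\frac1N+\ep+\|m^N_\bx-m_1\|^2_{-s}\Big).
\ee
The same bound holds for $\frac1N\sum_i\E[\sup_t|X^i_t-\bar X^i_t|^2]$, where $\bar X^i$ solves \eqref{state} from $(t_1,x^i)$ with the drift $-H_p(\bar X^i_t,Du(t,\bar X^i_t))$. If $m_1=m^N_\bx$, then also
\be\label{ratev}
\max_i\Big|\inf_\beta J^i(\beta)-U(t_1,x^i,m^N_\bx)\Big|\le C\Big(\frac1N+\sqrt\ep\Big).
\ee
In particular, every classical solution of \eqref{Nash} satisfies
$$\max_i|v^{N,i}(t,\bx)-U(t,x^i,m^N_\bx)|\le C/N\qquad\text{whenever }(t,m^N_\bx)\in K.$$
\end{thm}

For independent initial positions with law $m_1$, the last term of \eqref{rate} has expectation $O(1/N)$. The orders in $N$ and $\ep$ in \eqref{rate} are attained already for $F=G=0$ and $H=\sqrt{1+|p|^2}$. There the equilibrium consists of independent Brownian motions, and a constant drift of size $h$ costs $O(h^2)$ and translates the law by order $h$.

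The third theorem shows that robustness cannot be dispensed with.

\begin{thm}\label{thm.nec}
Assume \eqref{ass}. Suppose that there is $C>0$ such that, for each $(t_1,m_1)$ in a neighborhood of $(t_0,m_0)$, some deterministic path $m$ satisfies \eqref{rate} for all $N$, $\ep$, $\bx$ and all $\ep$-Nash equilibria from $(t_1,\bx)$. Then $(t_0,m_0)\in\cO$.
\end{thm}

\subsection*{Some standard tools}
The facts below also hold in a game $\pi$, with constants depending on $\pi$. Taking Fourier coefficients shows that the martingale and terminal conditions on $u$ are equivalent to
\be\label{mild}
u(t)=\E\Big[S_{T-t}G(\cdot,m(T))+\int_t^TS_{r-t}\big(F(\cdot,m(r))-H(\cdot,Du(r))\big)dr\,\Big|\,\cF_t\Big].
\ee

\begin{lem}\label{lem.est}
Assume \eqref{ass}.

{\rm(i)} For each continuous adapted $\cP$-valued $m$, \eqref{mild} has a unique solution $u[m]$ which is bounded in $C^1$, and $\|u[m](t)\|_k\le C_k$ for all $k$. If $v$ is bounded in $C^1$ and solves \eqref{mild} up to an error at most $h$ in $C^1$, then $\|v(t)-u[m](t)\|_{C^1}\le Ch$. For deterministic paths, $\sup_t\|u[m]-u[m']\|_k\le C_k\sup_t\|m-m'\|_{-s}$.

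{\rm(ii)} Let $k=-s$ or $k\ge s$, let $b(t)$ be bounded in $H^{|k|}$, and let $\partial_t\mu-\Delta\mu+\dv(b\mu)=g$. Then
$$\|\mu(t)\|_k\le C\Big(\|\mu(t_0)\|_k+\int_{t_0}^t\|g(r)\|_k\,dr\Big).$$
If $g=0$ and $b$ is bounded in every Sobolev space, then $\|\mu(t_0+\delta)\|_k\le C_{k,\delta}\|\mu(t_0)\|_{-s}$.
\end{lem}

\begin{proof}
The operator $S_t$ gains one derivative at the cost of a factor $Ct^{-1/2}$. Since $H$ is Lipschitz in $p$, the Picard iterates for \eqref{mild} converge in $C^1$. We have $|H(x,p)|\le C(1+|p|)$ and, for $j\geq1$,
$$\|H(\cdot,Du)\|_{C^j}\le C(\|u\|_{C^j})(1+\|u\|_{C^{j+1}}).$$
Gronwall's lemma with the kernel $t^{-1/2}$ then bounds the iterates in each $C^j$, by induction on $j$. The same lemma, applied to Duhamel's formula, gives the other estimates. For the last one, we gain one derivative at a time on successive subintervals.
\end{proof}

We use three operations on weak equilibria. First, a mixture of weak equilibria from one point is again one. Second, the conditional law of $(u,m)|_{[t,T]}$ given $\cF_t$ is almost surely a weak equilibrium from $(t,m(t))$, because the path space is Polish and the martingale property amounts to countably many identities. Third, a weak equilibrium $(u,m)$ from $(t_1,m_1)$ may be preceded by any deterministic solution of the two equations in \eqref{MFG} on $[t_0,t_1]$ which ends at $(\E[u(t_1)],m_1)$. Indeed, the jump of $u$ at $t_1$ then has mean zero.

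Given a profile, let $(Y^i,Z^i,M^i)$ solve
\be\label{BSDE}
dY^i_t=\big(H(X^i_t,Z^i_t)+\alpha^i_t\cdot Z^i_t-F(X^i_t,m^N_t)\big)dt+\sqrt2\,Z^i_t\cdot dB^i_t+dM^i_t,\qquad Y^i_T=G(X^i_T,m^N_T),
\ee
where $M^i$ is a martingale orthogonal to $B^i$. Backward equations of this form, with Lipschitz driver and square integrable data, have a unique square integrable solution \cite[Section 5]{EPQ}. For a stopping time $\tau$, let $J^i_\tau(\beta)$ be the cost on $[\tau,T]$ conditional on $\cF_\tau$, with $\zeta$ started from $1$ at $\tau$. Girsanov's theorem gives
$$J^i_\tau(\beta)=Y^i_\tau+\E\Big[\int_\tau^T\zeta_t\Lambda(X^i_t,\beta_t,Z^i_t)dt\,\Big|\,\cF_\tau\Big].$$
Hence $Y^i_\tau=\min_\beta J^i_\tau(\beta)$ and $|Y^i|\le C$. With $\bar\Lambda_t=\frac1N\sum_i\Lambda(X^i_t,\alpha^i_t,Z^i_t)$, the remaining regret is
\be\label{regret}
\cR_\tau=\frac1N\sum_i\big(J^i_\tau(\alpha^i)-Y^i_\tau\big)=\E\Big[\int_\tau^T\bar\Lambda_t\,dt\,\Big|\,\cF_\tau\Big].
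\ee
In an $\ep$-Nash equilibrium, $\E[\cR_\tau]\le\ep$ for every $\tau$. By It\^o's formula, a classical solution of \eqref{Nash} gives a $0$-Nash equilibrium with $Y^i_t=v^{N,i}(t,{\bf X}_t)$.

Finally, the densities $\zeta$ have bounded moments of all orders. Thus replacing $m^N$ by another flow $m'$ in the cost changes $J^i_\tau(\beta)$, uniformly in $i$ and $\beta$, by at most
\be\label{CSch}
C\,\E\Big[\sup_{t\in[\tau,T]}\|m^N_t-m'(t)\|^2_{-s}\,\Big|\,\cF_\tau\Big]^{1/2}.
\ee

\subsection*{An example}
For monotone couplings, the Lasry--Lions argument gives weak uniqueness and stability, so $\cO$ is the whole space. Coordination games lie at the opposite end. Let $d=1$, let $H=H(p)$ be even, put $\phi(x)=\cos2\pi x$, and take
$$F(x,m)=-a(\la\phi,m\ra)\phi(x),\qquad G(x,m)=-b(\la\phi,m\ra)\phi(x),$$
with $a,b$ smooth and nondecreasing. Then $\cW$ is simply the set where \eqref{MFG} has one solution. The argument is that of Milgrom and Roberts \cite{MR}; see also \cite{DFFN}.

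Given a continuous adapted $y$ with $|y|\le1$, solve \eqref{mild} with $y$ in place of $\la\phi,m\ra$. Call the solution $u^y$, which is even, let $m^y$ be the resulting flow, and put $\Gamma(y)=\la\phi,m^y\ra$. If $y\le y'$, then $q=\partial_x(u^{y'}-u^y)$ solves, up to a martingale, $-\partial_tq-q_{xx}+(Vq)_x=g$. Here $V$ is odd, and $g$ and $q(T)$ are odd and nonnegative on $[0,\frac12]$. Testing against the odd solutions of $\partial_t\psi=\psi_{xx}+V\psi_x$ which are nonnegative on $[0,\frac12]$ gives $q\ge0$ there. The drift toward $0$ is therefore stronger for $y'$, and one-dimensional comparison gives $\Gamma(y)\le\Gamma(y')$. So every weak equilibrium satisfies $\Gamma^n(-1)\le\la\phi,m\ra\le\Gamma^n(1)$. Both bounds are deterministic and converge monotonically to fixed points, which proves the claim.

For instance, let $a=0$ and let $b$ be odd and equal to $\lambda>0$ on $[\theta,\infty)$. Along any weak equilibrium, $e^{-4\pi^2(T-t)}\la\phi,m(t)\ra$ varies by at most $C\lambda$. For small $\lambda$ and $\theta$, it follows that $\cO$ contains $[0,T]\times\{|\la\phi,m\ra|\ge1/2\}$. On the other hand, for $\theta$ small enough, the best responses to the terminal costs $\pm\lambda\phi$ are both equilibria from all points near $(0,dx)$.

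\section{The set $\cO$ and the regularity of $U$}\label{sec.2}

Throughout the section $\bar w=(\bar u,\bar m)$ is an equilibrium from $(t_0,m_0)$. By parabolic regularity it is $C^\infty$ on $(t_0,T]\times\T^d$, and $\bar m>0$ there. We use the tubes
$$\cT_\delta=\{(t,m)\in[0,T]\times\cP:\ t>t_0-\delta,\ \|m-\bar m(t)\|_{-s}<\delta\}.$$

\subsection*{The local solution of the master equation}
Stability alone gives a smooth branch of equilibria.

\begin{lem}\label{lem.branch}
Assume \eqref{ass} and let $\bar w$ be stable at all times. There are $k_0$ and $\delta_0>0$ such that, for $(t_1,m_1)\in\cT_{2\delta_0}$ and $|\pi|_{k_0}<\delta_0$, the game $\pi$ has an equilibrium $(u^{t_1,m_1},m^{t_1,m_1})$ from $(t_1,m_1)$ with the following properties.

{\rm(i)} It is stable at time $t_1$, continuous in $t_1$ and uniformly Lipschitz in $(m_1,\pi)$. It is the restriction of $\bar w$ when $t_1\ge t_0$, $m_1=\bar m(t_1)$ and $\pi=0$.

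{\rm(ii)} The map $m_1\mapsto U^\pi(t_1,\cdot,m_1):=u^{t_1,m_1}(t_1)$ is the restriction of a $C^\infty$ map from a ball of $H^{-s}$ to $H^{s+1}$, whose derivatives are bounded uniformly in $t_1$ and $\pi$.

{\rm(iii)} We have $u^{t_1,m_1}(t)=U^\pi(t,\cdot,m^{t_1,m_1}(t))$ whenever $t\geq t_1$ and $(t,m^{t_1,m_1}(t))\in\cT_{2\delta_0}$. In this tube $U^\pi$ is a classical solution of the master equation of the game $\pi$.
\end{lem}

\begin{proof}
Let $\mathcal X=C([0,T];H^{s+1}\times H^{-s})$. For $w=(u,m)\in\mathcal X$, let $\mathcal K_{t_1}(w)$ be constant on $[0,t_1]$ and given for $t\ge t_1$ by
$$
\Big(S_{T-t}G(m(T))+\int_t^TS_{r-t}\big(F(m)-H(\cdot,Du)\big)(r)dr,\ \int_{t_1}^tS_{t-r}\dv\big(mH_p(\cdot,Du)\big)(r)dr\Big).
$$
The equilibria from $(t_1,m_1)$ are exactly the solutions of
\be\label{fp}
w-\mathcal K_{t_1}(w)=(0,S_{(\cdot-t_1)_+}m_1).
\ee
Note that the second component of a solution is $\cP$-valued, by uniqueness in Lemma \ref{lem.est}(ii).

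Since $H^s$ is an algebra, $\mathcal K_{t_1}$ is $C^\infty$. By the smoothing of $S_t$, it maps into H\"older continuous paths in $H^{s+3/2}\times H^{-s+1/2}$, with derivatives bounded on bounded sets. These derivatives are continuous in $t_1$ for the operator norms on $\mathcal X$, and $\mathcal K'_{t_1}(w)$ is compact.

For $t_1\in[t_0,T]$ put $\bar w_{t_1}=\bar w(\cdot\vee t_1)$. The kernel of $I-\mathcal K_{t_1}'(\bar w_{t_1})$ consists of the solutions of \eqref{LS}. This operator is therefore invertible, and its inverse is bounded uniformly in $t_1$ by compactness of $[t_0,T]$. The perturbation $\pi$ adds to $\mathcal K_{t_1}$ an affine map of norm at most $C|\pi|_{k_0}$, for $k_0$ large. The implicit function theorem now gives a solution of \eqref{fp} which is unique in a ball of fixed radius around $\bar w_{t_1\vee t_0}$, and gives (i) and (ii). It also shows that the derivatives of $U^\pi$ in $m$ are jointly continuous in $t_1$, $m_1$ and the directions.

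The restriction of this solution to $[t,T]$ lies in the corresponding ball for the time $t$. This proves the identity in (iii). Writing $(u,m)$ for the solution, we obtain
$$
U^\pi(t_1+h,m_1)-U^\pi(t_1,m_1)=\big[u(t_1+h)-u(t_1)\big]-\big[U^\pi(t_1+h,m(t_1+h))-U^\pi(t_1+h,m_1)\big].
$$
The path $m$ is $C^1$ in $H^{-s}$. Dividing by $h$ shows that $U^\pi$ has a right derivative in time, given by the master equation. This right derivative is continuous, so it is a derivative.
\end{proof}

The next lemma says that a weak equilibrium can differ from this branch only by leaving the tube.

\begin{lem}\label{lem.M}
In the setting of Lemma \ref{lem.branch}, let $(u,m)$ be a weak equilibrium from $(t_1,m_1)\in\cT_{\delta_0}$. Let $\tau$ be the exit time of $(t,m(t))$ from $\cT_{\delta_0}$, or $T$ if there is no exit, and set
$$q(t)=\P[\tau<T\,|\,\cF_t],\qquad e(t)=u(t)-U^0(t,\cdot,m(t)).$$
Then $\|e(t)\|_{C^1}\le Cq(t)$ almost surely on $\{t<\tau\}$. At most one weak equilibrium from $(t_1,m_1)$ has $\tau=T$ almost surely.
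\end{lem}

\begin{proof}
By the chain rule and \eqref{ME}, $e+\int(\Delta e+g)dr$ is a martingale up to $\tau$, where
$$g=H(\cdot,D_xU^0)-H(\cdot,Du)+\partial_mU^0\big[\dv\big(m(H_p(\cdot,Du)-H_p(\cdot,D_xU^0))\big)\big].$$
We have $\|g\|_\infty\le C\|e\|_{C^1}$. Moreover $e(\tau)$ is bounded in $C^1$ and vanishes if $\tau=T$. On $\{t<\tau\}$,
$$e(t)=\E\Big[S_{\tau-t}e(\tau)+\int_t^\tau S_{r-t}g(r)dr\,\Big|\,\cF_t\Big].$$
Hence $y(t)={\bf 1}_{t<\tau}\|e(t)\|_{C^1}$ satisfies
$$y(t)\le Cq(t)+C\int_t^T(r-t)^{-1/2}\E[y(r)|\cF_t]dr.$$
Since $q$ is a martingale and $y$ is bounded, iteration gives $y\le Cq$.

If $q=0$, then $e=0$, and $m$ solves the Fokker--Planck equation with drift $-H_p(\cdot,D_xU^0(t,\cdot,m(t)))$. This drift is Lipschitz in $m$, so Lemma \ref{lem.est}(ii) and Gronwall's lemma determine $m$.
\end{proof}

\subsection*{The linearized system}
We show that instability can be turned into multiplicity. Since the game is not potential, we also need the system \eqref{LS}$^*$, obtained from \eqref{LS} by replacing $\partial_mF$ and $\partial_mG$ with their transposes. The following fact is proved in the appendix.

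\begin{lem}\label{lem.LM}
Assume \eqref{ass}. A solution $(z,\mu)$ of \eqref{LS} or of \eqref{LS}$^*$ with $\mu(T)=0$ vanishes identically.
\end{lem}

\begin{lem}\label{lem.bif}
Assume \eqref{ass} and suppose that $\bar w$ is not stable at time $t_1$. For small $h>0$ there is $\kappa_h$ such that the game $(0,\kappa_h)$ has two distinct equilibria from $(t_1,\bar m(t_1))$, the restriction of $\bar w$ and another one $(u_h,m_h)$. As $h\to0$, $\kappa_h\to0$ and $u_h(t_1)\to\bar u(t_1)$ in $C^\infty$.
\end{lem}

\begin{proof}
Necessarily $t_1<T$. The operator $A=I-\mathcal K'_{t_1}(\bar w_{t_1})$ is Fredholm of index zero. Let $n\ge1$ be the dimension of its kernel, and $n^*$ that of the space of solutions $(z^*,\mu^*)$ of \eqref{LS}$^*$. For smooth $a$, put $\iota a=(S_{T-(\cdot\vee t_1)}a,0)$.

The equation $A(z,\mu)=\iota a$ is \eqref{LS} with $a$ added to $z(T)$. For a solution of it, $\la z,\mu^*\ra-\la z^*,\mu\ra$ is constant in time, because $H_{pp}$ is symmetric. This quantity vanishes at $t_1$ and equals $\la a,\mu^*(T)\ra$ at $T$.

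Let $E\subset C^\infty(\T^d)$ be the space of the values $\mu^*(T)$. By Lemma \ref{lem.LM}, $\dim E=n^*$. By the previous paragraph, $\iota E$ meets the range of $A$ only at $0$. Thus $n^*\le n$. Exchanging the two systems gives $n^*=n$, and so $A\mathcal X+\iota E=\mathcal X$.

It follows that the map
$$(w,a)\mapsto w-\mathcal K_{t_1}(w)-(0,S_{(\cdot-t_1)_+}\bar m(t_1))-\iota a$$
from $\mathcal X\times E$ to $\mathcal X$ is a submersion at $(\bar w_{t_1},0)$, with finite dimensional kernel. Fix a nonzero $(z,\mu)\in\ker A$. There is a smooth curve of zeros $(w_h,a_h)$ with
$$w_h=(u_h,m_h)=\bar w_{t_1}+h(z,\mu)+o(h),\qquad a_h=o(h).$$
The smooth function $\phi=\mu(T)$ is nonzero by Lemma \ref{lem.LM}. Set
$$\kappa_h(x,y)=a_h(x)\,\frac{\phi(y)-\la\phi,\bar m(T)\ra}{\la\phi,m_h(T)-\bar m(T)\ra}.$$
The denominator is $h\|\phi\|_0^2+o(h)$, so $\kappa_h\to0$ in $C^\infty$. The integral of $\kappa_h(x,\cdot)$ is $0$ against $\bar m(T)$ and $a_h(x)$ against $m_h(T)$. Hence both pairs are equilibria of the game $(0,\kappa_h)$. Finally, $u_h(t_1)$ converges in $H^{s+1}$ and is bounded in every $H^k$.
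\end{proof}

\subsection*{The concatenation of equilibria}
A small change of the running cost lets us reach any nearby smooth pair exactly.

\begin{lem}\label{lem.steer}
Assume \eqref{ass}, fix $\eta>0$ and $k\ge s$, and put $\ell=k+8$. There are $c,C>0$ with the following property. Let $t_1\in[t_0+\eta,T]$, and let $u_1$ and $m_1\in\cP$ be smooth, with
$$\sigma:=\|u_1-\bar u(t_1)\|_\ell+\|m_1-\bar m(t_1)\|_\ell\le c.$$
There is $f\in C([0,T];C^\infty)$, vanishing outside $(t_0,t_1)$, with $|f|_k\le C\sigma$, such that the two equations in \eqref{MFG} with $F+f$ in place of $F$ have a solution on $[t_0,t_1]$ with $m(t_0)=m_0$ and $(u,m)(t_1)=(u_1,m_1)$.
\end{lem}

\begin{proof}
Write the equations as $\partial_tw=V(w)$, where $V=(\Psi,\Phi)$ with
$$\Psi(u,m)=-\Delta u+H(\cdot,Du)-F(\cdot,m),\qquad\Phi(u,m)=\Delta m+\dv(mH_p(\cdot,Du)).$$
Let $Q(r,w)=w+rV(w)+\frac{r^2}2V'(w)V(w)$. Let $\chi$ be smooth, equal to $1$ near $0$ and to $0$ on $(-\infty,-\eta/2]$. With $w_1=(u_1,m_1)$, define
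$$\hat w(t)=(\hat u,\hat m)(t)=\bar w(t)+\chi(t-t_1)\big(Q(t-t_1,w_1)-Q(t-t_1,\bar w(t_1))\big).$$
Then $\hat w(t_1)=w_1$, and $\hat m$ has mass one. For small $c$, $\hat m$ is bounded below by a positive constant on $[t_1-\eta/2,t_1]$. The difference $\hat w-\bar w$ and its time derivatives are $O(\sigma)$ in $H^{k+4}$. The defect $\partial_t\hat w-V(\hat w)$ is zero for $t\le t_1-\eta/2$. It vanishes at $t_1$ together with its first time derivative, since $Q(t-t_1,w_1)$ is the second order Taylor polynomial of $\hat w$ at $t_1$.

For each $t\in[t_1-\eta/2,t_1]$ we solve $\Phi(\hat u+v,\hat m)=\partial_t\hat m$ for a small $v(t)$ of mean zero. The linearization $v\mapsto\dv(\hat mH_{pp}(\cdot,D\hat u)Dv)$ is uniformly elliptic. It is thus an isomorphism between the mean zero subspaces of $H^{k+2}$ and $H^k$. The implicit function theorem gives $v$, with $\|v\|_{k+2}+\|\partial_tv\|_{k+2}\le C\sigma$, and $v$ is smooth by elliptic regularity. By local uniqueness and the properties of the defect, $v$ extends by zero to earlier times, and $v(t_1)=\partial_tv(t_1)=0$.

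Take $(u,m)=(\hat u+v,\hat m)$ and $f=\Psi(u,m)-\partial_tu$ on $[t_0,t_1]$. Then $|f|_k\le C\sigma$, and $f$ vanishes near $t_0$ and at $t_1$. We extend it by zero.
\end{proof}

We can now propagate uniqueness from the initial point to a neighborhood of the whole trajectory. The hypothesis is that, for some $k\geq s$ and $c,C>0$,
\be\label{P}
\begin{cases}
\text{if $|f|_k\le c$, every weak equilibrium of the game $(f,0)$ from $(t_0,m_0)$}\\
\text{satisfies }\ \E\big[\sup_t\|m(t)-\bar m(t)\|^2_{-s}\big]\le C|f|_k^2.
\end{cases}
\ee

\begin{prop}\label{prop.prop}
Assume \eqref{ass} and \eqref{P}. If $(t_0,m_0)\in\operatorname{int}\cW$ and $\bar w$ is stable at all times, then $(t_0,m_0)\in\cO$.
\end{prop}

\begin{proof}
Choose $\eta>0$ such that $(t,\bar m(t))\in\operatorname{int}\cW$ for $t_0\le t\le(t_0+2\eta)\wedge T$. It is enough to find $r_1>0$ such that $(t_1,m_1)\in\cW$ whenever $t_1\ge t_0+\eta$ and $\|m_1-\bar m(t_1)\|_{-s}<r_1$.

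Let $(u,m)$ be a weak equilibrium from such a point. We take $\tau,q,e$ from Lemma \ref{lem.M} and $\ell$ from Lemma \ref{lem.steer}. By Lemma \ref{lem.M}, we only need to prove that $\tau=T$ almost surely. Set $\rho(t)=\|m(t)-\bar m(t)\|_\ell$, which is finite and continuous for $t>t_1$.

\smallskip\noindent{\it Step 1: A bound on the value function.}
We claim that there are $c_1\in(0,\delta_0)$ and $C$, independent of $(t_1,m_1)$ and $(u,m)$, such that for each $t\in(t_1,T)$
\be\label{claim}
\|u(t)-\bar u(t)\|_{\ell+2}\le C\rho(t)\quad\text{almost surely on }\{t<\tau,\ \rho(t)\le c_1\}.
\ee
Lemmas \ref{lem.est}, \ref{lem.branch} and \ref{lem.M} give, on this event,
\be\label{two}
\|U^0(t,\cdot,m(t))-\bar u(t)\|_{\ell+2}\le C\rho(t),\qquad
\|e(t)\|^2_{\ell+2}\le\|e(t)\|_0\|e(t)\|_{2\ell+4}\le Cq(t).
\ee
Fix a typical outcome in the event and $\theta\in(0,1)$. We form a weak equilibrium from $(t,m(t))$ by following, with probability $\theta$, the conditional law of $(u,m)$ given $\cF_t$, and otherwise the branch of Lemma \ref{lem.branch}. Its mean value function at time $t$ is $U^0(t,\cdot,m(t))+\theta e(t)$.

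If $c_1$ and $\theta$ are small, Lemma \ref{lem.steer} extends it to a weak equilibrium from $(t_0,m_0)$ of a game $(f,0)$, with $|f|_k\le C(\rho(t)+\theta\sqrt{q(t)})$. With probability at least $\theta q(t)$, this equilibrium reaches the distance $\delta_0$ from $\bar m$. By \eqref{P},
$$\delta_0^2\,\theta q(t)\le C\big(\rho(t)^2+\theta^2q(t)\big).$$
Fixing $\theta$ small gives $q(t)\le C\rho(t)^2$. Together with \eqref{two}, this proves \eqref{claim}.

\smallskip\noindent{\it Step 2: There is no exit.}
Let $t_2=(t_1+\delta)\wedge T$. Since $\|\partial_tm\|_{-s}\le C$, we have $\|m-\bar m\|_{-s}\le r_1+C\delta<\delta_0$ on $[t_1,t_2]$ when $r_1$ and $\delta$ are small. If $t_2=T$, we are done.

Otherwise, split $m$ into the solutions of its own linear Fokker--Planck equation with the initial data $\bar m(t_1)$ and $m_1-\bar m(t_1)$. The first datum is bounded in $H^{\ell+2}$, uniformly in $t_1\ge t_0+\eta$. Lemma \ref{lem.est}(ii) then gives
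$$\rho(t_2)\le C\delta+C_\delta r_1\quad\text{almost surely.}$$
The difference $m-\bar m$ solves the same linear equation with the source $\dv\big(\bar m(H_p(\cdot,Du)-H_p(\cdot,D\bar u))\big)$, whose $H^\ell$ norm is at most $C\|u-\bar u\|_{\ell+2}$. After $t_2$, no exit occurs as long as $\rho\le c_1$. During this time \eqref{claim} and Gronwall's lemma give $\rho(t)\le C\rho(t_2)$, with $C$ independent of $\delta$ and $r_1$. We choose $\delta$, and then $r_1$, so that $C\rho(t_2)\le c_1/2$. Then $\rho$ never reaches $c_1$ on $[t_2,T]$, and $\tau=T$.
\end{proof}

\subsection*{The consequences of robust uniqueness}
We prove Theorem \ref{thm.reg}, except for the robustness of uniqueness at the points of $\cO$, which is shown in section \ref{sec.4}.

\begin{proof}[Proof of Theorem \ref{thm.reg}]
{\it Part 1: The regularity of $U$.} The invariance of $\cO$ is clear from \eqref{defO}. Let $(t_0,m_0)\in\cO$. Its trajectory is compact, so we may decrease $\delta_0$ until $\cT_{2\delta_0}\subset\cW$. Then $U=U^0$ in the tube, and Lemma \ref{lem.branch} gives the regularity. Equilibria from points near $(t_0,m_0)$ stay in the tube, and their restrictions belong to the branch. They are thus stable at all times, and $\cO$ is open.

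\smallskip\noindent{\it Part 2: Robust uniqueness implies membership in $\cO$.} Let uniqueness be robust at $(t_0,m_0)$, so that $(t_0,m_0)\in\operatorname{int}\cW$. Suppose that $\bar w$ is not stable at some time $t_1$. If $t_1=t_0$, Lemma \ref{lem.bif} contradicts robustness.

If $t_1>t_0$, mix the two equilibria of Lemma \ref{lem.bif} with equal weights. Apply Lemma \ref{lem.steer} with $m_1=\bar m(t_1)$ and $u_1=(\bar u(t_1)+u_h(t_1))/2$. We obtain a weak equilibrium from $(t_0,m_0)$ of a game $\pi_h=(f_h,\kappa_h)$, with $|\pi_h|_k\to0$ for any prescribed $k$. It is not deterministic, whereas the game $\pi_h$ also has a deterministic equilibrium. This is again a contradiction.

Thus $\bar w$ is stable at all times. For small $f$, the only weak equilibrium of the game $(f,0)$ from $(t_0,m_0)$ is then that of Lemma \ref{lem.branch}, which is Lipschitz in $f$. Hence \eqref{P} holds, and Proposition \ref{prop.prop} applies.
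\end{proof}

\section{The convergence of the Nash equilibria}\label{sec.3}

We prove Theorem \ref{thm.rate} through three lemmas. Fix $(t_0,m_0)\in\cO$, with equilibrium $\bar w$, and take $\delta_0$ in Lemma \ref{lem.branch} so small that $\cT_{2\delta_0}\subset\cW$.

We begin with a formula for weighted empirical measures. Given a profile, a stopping time $\tau$ and controls $\beta^i$, let $\zeta^i$ be the density for the deviation of player $i$ to $\beta^i$, with $\zeta^i_\tau=1$. For $t\ge\tau$, set
$$\nu_t=\frac1N\sum_i\zeta^i_t\delta_{X^i_t},\qquad j_t=\frac1N\sum_i\zeta^i_t\beta^i_t\delta_{X^i_t}.$$
It\^o's formula gives
\be\label{nu}
d\nu_t=(\Delta\nu_t-\dv j_t)dt+dM_t,\qquad \E[(M^*)^4]\le CN^{-2},
\ee
where $M_\tau=0$ and $M^*=\sup_t\|M_t\|_{2-s}$. Indeed, $M$ is the average of $N$ integrals against the independent $B^i$, with integrands bounded in $H^{2-s}$ by $C\zeta^i$, and the Burkholder--Davis--Gundy inequality applies. If $\beta^i=\alpha^i$ for all $i$, then $\nu=m^N$.

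The first lemma is qualitative. Averaging over the deviating player is the idea of \cite{La}. We need a version which holds at stopping times, however small the probability of the event considered.

\begin{lem}\label{lem.Q}
Assume \eqref{ass}. For each $\eta>0$ there are $N_0$ and $\ep_0>0$ such that, for $N\ge N_0$, every profile and every stopping time $\tau$,
$$\max_i|Y^i_\tau-U(\tau,X^i_\tau,m^N_\tau)|\le\eta\quad\text{almost surely on }\{(\tau,m^N_\tau)\in\overline{\cT_{\delta_0}},\ \cR_\tau\le\ep_0\}.$$
\end{lem}

\begin{proof}
Suppose not. Along a sequence $N\to\infty$ there are profiles, stopping times $\tau$ and events in $\cF_\tau$ of positive probability on which the inequality fails, $(\tau,m^N_\tau)\in\overline{\cT_{\delta_0}}$, and $\cR_\tau\to0$ uniformly. By compactness we may shrink the events and pass to a subsequence so that $(\tau,m^N_\tau)$ converges uniformly on them to a point $(t_*,m_*)\in\overline{\cT_{\delta_0}}$. We condition on these events and freeze $m^N$ before $\tau$.

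\smallskip\noindent{\it Step 1: The limit flow.}
By \eqref{nu}, $m^N$ is the sum of a uniformly Lipschitz path in $H^{-s}$ and a vanishing martingale. Along a subsequence it therefore converges in law in $\mathcal C=C([0,T];\cP)$ to some $m$. We give $m$ its natural filtration $(\cF^m_t)$ and let $u=u[m]$.

Fix $\delta>0$. Approximating $u$ by step processes and then by continuous functions of the past, we find a continuous nonanticipative $v:[0,T]\times\mathcal C\to H^{s+1}$, bounded independently of $\delta$, with
$$\E\int_{t_*}^T\|v(t,m)-u(t)\|_{s+1}dt\le\delta.$$
For $\omega\in\mathcal C$, put
$$\varphi(t,\omega)=S_{T-t}G(\cdot,\omega(T))+\int_t^TS_{r-t}\big(F(\cdot,\omega(r))-H(\cdot,Dv(r,\omega))\big)dr.$$
This map is bounded and continuous into $H^{s+1}$. Comparing it with \eqref{mild}, we see that $\psi=\varphi-v$ satisfies
\be\label{proj}
\E\int_{t_*}^T\big\|\E[\psi(t,m)|\cF^m_t]\big\|_s\,dt\le C\delta.
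\ee

\smallskip\noindent{\it Step 2: The limit is a weak equilibrium.}
We test the equation for $\nu-M$ pathwise against $\varphi(\cdot,m^N)$. For any controls $\beta^i$ of finite cost, this gives
\be\label{dual}
\begin{split}
\frac1N\sum_i\E[J^i_\tau(\beta^i)]={}&\E\la\varphi(\tau,m^N),m^N_\tau\ra+\E\int_\tau^T\frac1N\sum_i\zeta^i_t\Lambda\big(X^i_t,\beta^i_t,Dv(t,m^N)(X^i_t)\big)dt\\
&+\E\int_\tau^T\la\psi(t,m^N),-\dv j_t\ra dt+O(N^{-1/2}).
\end{split}
\ee
We use two choices of controls. We claim that in both cases the last integral converges to
$$\E\int_{t_*}^T\la\psi(t,m),\gamma_t\ra dt,$$
where $\gamma$ is adapted to $(\cF^m_t)$ and bounded in $H^{-s}$ independently of $\delta$. By \eqref{proj}, this limit is $O(\delta)$.

The first choice is $\beta^i=\alpha^i$. The paths $n^N_t=-\int_\tau^{t\vee\tau}\dv j_r\,dr$ are uniformly Lipschitz in $H^{-s}$. By \eqref{nu}, they converge in law, jointly with $m^N$, to the adapted process
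$$n_t=m(t)-m_*-\int_{t_*}^{t\vee t_*}\Delta m(r)dr.$$
The map $(\omega,n)\mapsto\int\la\psi(t,\omega),dn_t\ra$ is bounded and continuous when $n$ ranges over paths with a given Lipschitz constant. So the claim holds with $\gamma=\partial_tn$.

The second choice is $\beta^i_t=b(t,m^N)(X^i_t)$, where $b=-H_p(\cdot,Dv)$. Then $j=b\nu$, and the term containing $\Lambda$ vanishes. Let $\hat\nu(\cdot,\omega)$ solve the linear Fokker--Planck equation with drift $b(\cdot,\omega)$ from $(t_*,m_*)$. It is continuous and nonanticipative in $\omega$. Lemma \ref{lem.est}(ii), applied to $\nu-M-\hat\nu$, gives $\E\sup_{t\geq\tau}\|\nu_t-\hat\nu(t,m^N)\|_{-s}\to0$. So the claim holds with $\gamma_t=-\dv(b\hat\nu)(t,m)$.

The average cost of the first choice exceeds that of the second by at most $\E[\cR_\tau]$, which tends to zero. Subtracting the two instances of \eqref{dual} and using \eqref{Lam}, we find
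$$\limsup_N\ \E\int_\tau^T\frac1N\sum_i|\alpha^i_t-b(t,m^N)(X^i_t)|^2dt\le C\delta.$$
Hence $\E\sup_t\|n_t+\int_{t_*}^{t\vee t_*}\dv(b(r,m)m(r))dr\|_{-s}\le C\sqrt\delta$. Letting $\delta\to0$ gives $\partial_tn=\dv(mH_p(\cdot,Du))$. Thus $(u,m)$ is a weak equilibrium from $(t_*,m_*)$.

\smallskip\noindent{\it Step 3: The values.}
Since $(t_*,m_*)\in\cW$, the pair $(u,m)$ is deterministic and $u(t_*)=U(t_*,\cdot,m_*)$. Therefore $\E\sup_t\|m^N_t-m(t)\|^2_{-s}\to0$. If $m^N$ is replaced by $m$ in the costs, the value of player $i$ at time $\tau$ is $u(\tau,X^i_\tau)$. So \eqref{CSch} gives $\E\max_i|Y^i_\tau-u(\tau,X^i_\tau)|\to0$. As $U$ is continuous, this contradicts the choice of the events.
\end{proof}

Choose a neighborhood $\cN\subset\cT_{\delta_0}$ of $(t_0,m_0)$ from which the equilibria stay within $\delta_0/4$ of $\bar m$. Consider an $\ep$-Nash equilibrium from $(t_1,\bx)$ with $(t_1,m^N_\bx)\in\cN$, and let $(u,m)$ be the equilibrium from $(t_1,m^N_\bx)$. Let $\tau$ be the exit time of $(t,m^N_t)$ from $\cT_{\delta_0}$, or $T$ if there is no exit. For $t\le\tau$, set
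$$
p^i_t=D_xU(t,X^i_t,m^N_t),\qquad \xi^i_t=Y^i_t-U(t,X^i_t,m^N_t),\qquad A_t=\frac1N\sum_i|\alpha^i_t+H_p(X^i_t,p^i_t)|^2.
$$
The next lemma is a stopped form of the energy estimate of \cite{CDLL}.

\begin{lem}\label{lem.energy}
Assume \eqref{ass}. For each $i$,
$$\E|\xi^i_{t_1}|^2+\E\int_{t_1}^\tau A_t\,dt\le C\Big(N^{-2}+\ep+\E\max_j|\xi^j_\tau|^2\Big).$$
\end{lem}

\begin{proof}
Let $D_mU(t,x,m,y)=D_y\partial_mU(t,x,m)[\delta_y]$ and $U^i(t,\bx)=U(t,x^i,m^N_\bx)$. The map $y\mapsto\delta_y$ is $C^2$ into $H^{-s}$. By Lemma \ref{lem.branch}, $D_mU$ is bounded and $U^i$ is $C^{1,2}$ in the tube, with
$$
D_{x^j}U^i={\bf 1}_{i=j}D_xU+\frac1ND_mU(t,x^i,m^N_\bx,x^j),\qquad
\sum_j\Delta_{x^j}U^i=\Delta_xU+\partial_mU[\Delta m^N_\bx]+O(N^{-1}).
$$
By \eqref{ME}, the drift of $U^i(t,{\bf X}_t)$ is
$$
H(X^i,p^i)+\alpha^i\cdot p^i-F(X^i,m^N)+\frac1N\sum_j\big(\alpha^j+H_p(X^j,p^j)\big)\cdot D_mU(t,X^i,m^N,X^j)+O(N^{-1}).
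$$
Put $\bar Z=\frac1N\sum_j|Z^j-p^j|^2$. By \eqref{Lam}, $A\le C(\bar Z+\bar\Lambda)$. Comparing with \eqref{BSDE}, we see that the drift of $\xi^i$ is bounded by
$$C\big(|Z^i-p^i|+\bar Z^{1/2}+\bar\Lambda^{1/2}+N^{-1}\big).$$
The component of $\xi^i$ along $B^i$ alone contributes
$$2|Z^i-D_{x^i}U^i|^2dt\ge\big(\tfrac32|Z^i-p^i|^2-CN^{-2}\big)dt$$
to its quadratic variation. We apply It\^o's formula to $e^{\lambda t}|\xi^i_t|^2$ with $\lambda$ large. Young's inequality and \eqref{regret} give
$$
\E|\xi^i_{t_1}|^2+\E\int_{t_1}^\tau e^{\lambda t}|Z^i_t-p^i_t|^2dt\le\frac12\E\int_{t_1}^\tau e^{\lambda t}\bar Z_t\,dt+C\big(N^{-2}+\ep+\E|\xi^i_\tau|^2\big).
$$
Averaging over $i$ bounds the integral of $\bar Z$, and hence that of $A$. Inserting this bound back gives the estimate for $\xi^i_{t_1}$.
\end{proof}

\begin{lem}\label{lem.exit}
Assume \eqref{ass}. Then
$$
\E\sup_{t\le\tau}\|m^N_t-m(t)\|^2_{-s}\le C\Big(\frac1N+\E\int_{t_1}^\tau A_t\,dt\Big)\quad\text{and}\quad
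\P[\tau<T]\le C\Big(\frac1{N^2}+\E\int_{t_1}^\tau A_t\,dt\Big).
$$
\end{lem}

\begin{proof}
Let $b=-H_p(\cdot,Du)$, and take $M$ from \eqref{nu} for $\nu=m^N$, started at $t_1$. Then $m^N-m-M$ solves the Fokker--Planck equation with drift $b$, zero initial datum and source
$$\Delta M-\dv(bM)-\dv\Big(\frac1N\sum_i\big(\alpha^i_t-b(t,X^i_t)\big)\delta_{X^i_t}\Big).$$
Since $u(t)=U(t,\cdot,m(t))$, the $H^{-s}$ norm of the source is at most $C(M^*+A_t^{1/2}+\|m^N_t-m(t)\|_{-s})$ for $t\le\tau$. Lemma \ref{lem.est}(ii) and Gronwall's lemma give
$$\sup_{t\le\tau}\|m^N_t-m(t)\|_{-s}\le CM^*+C\Big(\int_{t_1}^\tau A_t\,dt\Big)^{1/2}.$$
The first estimate follows. On $\{\tau<T\}$ the left-hand side is at least $\delta_0/2$. The second estimate then follows from Markov's inequality, applied to $(M^*)^4$ and to $\int A_t\,dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rate}]
The $\xi^j_\tau$ are bounded and vanish when $\tau=T$. Since $\P[\cR_\tau>\ep_0]\le\ep/\ep_0$, Lemma \ref{lem.Q} gives, for $N\ge N_0$,
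$$\E\max_j|\xi^j_\tau|^2\le\eta^2\,\P[\tau<T]+C\ep/\ep_0.$$
Lemmas \ref{lem.energy} and \ref{lem.exit} now yield
\be\label{absorb}
\P[\tau<T]\le C_1\big(N^{-2}+\ep+\ep/\ep_0+\eta^2\,\P[\tau<T]\big),
\ee
where $C_1$ does not depend on $\eta$. We fix $\eta$ by $C_1\eta^2=1/8$ and absorb the last term. Returning to Lemma \ref{lem.energy}, we obtain
$$\P[\tau<T]+\E\int_{t_1}^\tau A_t\,dt+\max_i\E|\xi^i_{t_1}|^2\le C(N^{-2}+\ep).$$
After increasing $C$, this also holds for $N<N_0$, because the left-hand side is bounded.

Since $\E[Y^i_{t_1}]=\inf_\beta J^i(\beta)$, we have proved \eqref{ratev} in $\cN$. The first estimate of Lemma \ref{lem.exit} gives \eqref{rate} with $m_1=m^N_\bx$, as the event $\{\tau<T\}$ contributes at most $C\P[\tau<T]$. In the same way,
$$\E\int_{t_1}^T\frac1N\sum_i|\alpha^i_t+H_p(X^i_t,Du(t,X^i_t))|^2dt\le C(N^{-1}+\ep),$$
and Gronwall's lemma gives the bound on $X^i-\bar X^i$.

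Now let $(t_1,m_1)$ range over a compact neighborhood of $(t_0,m_0)$ inside the interior of $\cN$, and let $\bx$ be arbitrary. If $(t_1,m^N_\bx)\in\cN$, we use the Lipschitz dependence in Lemma \ref{lem.branch}(i). Otherwise $\|m^N_\bx-m_1\|_{-s}$ is bounded below and the estimates are trivial. Finitely many such neighborhoods cover $K$.
\end{proof}

\section{The converse implications}\label{sec.4}

Both remaining statements rely on the usual construction of approximate Nash equilibria from the limit problem. Its randomness serves as a public signal.

\begin{lem}\label{lem.C}
Assume \eqref{ass}. Let $v$ be progressively measurable and bounded in $H^{s+1}$, and let $m$ solve the Fokker--Planck equation with drift $-H_p(\cdot,Dv)$ from $(t_1,m_1)$. Suppose that $\|Dv-Du[m]\|_\infty\le h$. If $m^N_{\bx_N}\to m_1$, there are $\ep_N$-Nash equilibria from $(t_1,\bx_N)$ with
$$\limsup_N\ep_N\le Ch^2\quad\text{and}\quad\E\sup_t\|m^N_t-m(t)\|_{-s}^2\to0.$$
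The constant depends only on $H$ and $T$. The same holds in every game $\pi$.
\end{lem}

\begin{proof}
Add Brownian motions independent of the original probability space, and let $\alpha^i_t=-H_p(X^i_t,Dv(t,X^i_t))$. The convergence of $m^N$ follows from \eqref{nu} and Lemma \ref{lem.est}(ii). By \eqref{CSch}, we may replace $m^N$ by $m$ in all the costs, with an error $o(1)$.

Let $u=u[m]$, and let $\varphi(t)$ be the expression inside the conditional expectation in \eqref{mild}. The $B^i$ remain Brownian motions if the whole original $\sigma$-field is added to the filtration. We may therefore apply It\^o's formula to $\zeta_t\varphi(t,X^i_t)$, and obtain
$$
J^i(\beta)=\E[u(t_1,x^i)]+\E\int_{t_1}^T\zeta_t\big(L(X^i_t,\beta_t)+H(X^i_t,Du(t,X^i_t))+\beta_t\cdot D\varphi(t,X^i_t)\big)dt+o(1).
$$
Conditioning on $\cF_t$ replaces $D\varphi$ by $Du$, and the integrand becomes $\zeta_t\Lambda(X^i_t,\beta_t,Du(t,X^i_t))$. By \eqref{Lam}, this is nonnegative for all $\beta$ and at most $Ch^2$ for $\beta=\alpha^i$.
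\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.nec}]
We check the three hypotheses of Proposition \ref{prop.prop}. Lemma \ref{lem.C} with $h=0$ and \eqref{rate} show that every weak equilibrium from a point near $(t_0,m_0)$ has the given deterministic flow. Thus $(t_0,m_0)\in\operatorname{int}\cW$. Let $\bar w$ be its equilibrium. For general $h$, the same argument shows that each pair $(v,m)$ from $(t_0,m_0)$ as in Lemma \ref{lem.C} satisfies
\be\label{EB}
\E\sup_t\|m(t)-\bar m(t)\|^2_{-s}\le Ch^2.
\ee
By Lemma \ref{lem.est}(i), a weak equilibrium of the game $(f,0)$ is such a pair, with $h\le C|f|_s$. This gives \eqref{P}.

Finally, let $(z,\mu)$ solve \eqref{LS} along $\bar w$ on $[t_1,T]$. Let $\sigma=\pm1$ be a fair coin revealed at time $t_1$. For small $\theta$, put
$$v=\bar u+\theta\sigma z{\bf 1}_{[t_1,T]},$$
and let $m$ be the corresponding flow. By Lemma \ref{lem.est}(ii), $m=\bar m$ before $t_1$, and $m=\bar m+\theta\sigma\mu+O(\theta^2)$ in $H^{-s}$ afterwards. Then $v$ solves \eqref{mild} up to an error $O(\theta^2)$ in $C^1$. Indeed, the first order terms cancel by \eqref{LS} for $t\ge t_1$, and have conditional mean zero for $t<t_1$. Hence \eqref{EB} applies with $h=C\theta^2$ and gives $\theta^2\sup_t\|\mu(t)\|^2_{-s}\le C\theta^4$. It follows that $\mu=0$, and then $z=0$.
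\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm.reg}]
Let $(t_0,m_0)\in\cO$. We repeat section \ref{sec.3} for a game $\pi$ with $|\pi|_{k_0}$ small, using $U^\pi$ and the branch of Lemma \ref{lem.branch}. The trajectories from $\cN$ stay within $\delta_0/2$ of $\bar m$. Lemmas \ref{lem.energy} and \ref{lem.exit} use only this fact and Lemma \ref{lem.branch}, so they hold with constants independent of $\pi$. We take $C_1$ in \eqref{absorb} to be such a constant.

For any profile, passing to the game $\pi$ changes each $J^i_\tau(\beta)$, and thus $Y^i_\tau$ and $\cR_\tau$, by at most $C|\pi|_{k_0}$. Also $|U^\pi-U|\le C|\pi|_{k_0}$. For small $\pi$, Lemma \ref{lem.Q} therefore holds in the game $\pi$ with $2\eta$ and $\ep_0/2$ in place of $\eta$ and $\ep_0$. Since $C_1(2\eta)^2=1/2$, the absorption in \eqref{absorb} still works.

Thus \eqref{rate} holds in the game $\pi$, on a neighborhood of $(t_0,m_0)$ which does not depend on $\pi$. By Lemma \ref{lem.C} with $h=0$, every weak equilibrium of this game from a point of that neighborhood coincides with the branch. So uniqueness is robust.
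\end{proof}

\appendix
\section{The proof of Lemma \ref{lem.LM}}

The method is that of \cite{LM}, used for forward-backward systems in \cite{BC,CS}. We include the short argument because our data vanish at the terminal time.

\begin{proof}
The solution is smooth on $(t_1,T]\times\T^d$, and $z(T)=0$. Fix $t'\in(t_1,T)$ and set $w(t)=(Dz,\mu)(T-t)$ for $0\le t\le T-t'$. Then $w(0)=0$ and
$$\|\partial_tw+\mathcal Aw\|_0\le C_0\|w\|_1,\qquad\mathcal A=\operatorname{diag}(-\Delta,\Delta).$$
Let $\delta\le T-t'$, $n\ge1$ and $\phi(t)=n(\delta-t)^2/2$. Take $\lambda\in\R$ and a $C^1$ function $y$ with $y(0)=y(\delta)=0$, and put $\tilde y=e^\phi y$. Integration by parts gives
$$
\int_0^\delta e^{2\phi}|y'+\lambda y|^2dt=\int_0^\delta\Big(|\tilde y'|^2+\big((\lambda-\phi')^2+n\big)|\tilde y|^2\Big)dt.
$$
Since $|\phi'|\le n\delta$, we have $1+|\lambda|\le(\delta+2n^{-1/2})((\lambda-\phi')^2+n)$.

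Let $\chi$ be smooth, with $\chi=1$ on $[0,\delta/2]$ and $\chi(\delta)=0$. Applying the above to the Fourier coefficients of $\chi w$, we get
$$
\int_0^\delta e^{2\phi}\|\chi w\|_1^2dt\le2(\delta+2n^{-1/2})\int_0^\delta e^{2\phi}\big(C_0^2\|\chi w\|_1^2+|\chi'|^2\|w\|_0^2\big)dt.
$$
If $8C_0^2\delta\le1$ and $n$ is large, the first term on the right is absorbed. Since $\phi$ is decreasing,
$$\int_0^{\delta/4}\|w\|_1^2dt\le Ce^{2\phi(\delta/2)-2\phi(\delta/4)},$$
which tends to zero as $n\to\infty$. Thus $w=0$ on $[0,\delta/4]$. Repeating the argument gives $\mu=0$ on $[t',T]$. As $t'$ is arbitrary, $\mu=0$, and the equation for $z$ gives $z=0$.
\end{proof}

\end{document}
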